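\documentclass[letterpaper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Mk}{\mathsf{M}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\minus}{\smallsetminus}
\newcommand{\sd}{\vartriangle}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\ep}{\mbox{$\quad\blacksquare$}}
\newcommand{\proof}[1]{\noindent\textbf{Proof #1: }}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}

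\begin{document}
\title{Coarse separation and the rank of abelian splittings\\ of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a CAT(0) group is coarsely separated by sets of growth $O(r^n)$ if and only if it virtually splits over a virtually abelian subgroup of rank at most $n$. Consequently, the least rank of such a splitting is a quasi-isometry invariant of CAT(0) groups. This extends the theorems of Stallings ($n=0$) and Papasoglu ($n=1$) to all ranks, for this class of groups, and answers for them two questions of Bensaid, Genevois and Tessera.

The separating sets are replaced by subsets of the Poisson boundary which minimize a weighted perimeter. The growth of the minimizers is not controlled at any fixed scale. The main step is to prove that, in spite of this, no copy of $\ZZ^{n+1}$ can stabilize a limit of minimizers.

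The proof applies to every finitely presented non-amenable group whose amenable subgroups are finitely generated, virtually abelian and undistorted.
\end{abstract}

\section{Introduction}
The aim of this work is to read off, from the large-scale geometry of a CAT(0) group, whether it splits over a virtually abelian subgroup, and what the rank of that subgroup has to be. By a CAT(0) group we mean a group $G$ acting properly and co-compactly by isometries on a proper CAT(0) space $X$. The relation between the asymptotics of $X$ and the abelian splittings of $G$ is the problem which led Guralnik \cite{Gu} to his decompositions of the boundary of $X$. One direction is easy: if $G$ splits over $\ZZ^n$, then the flat torus theorem provides an $n$-flat which coarsely separates $X$, and \cite{Gu} studies the trace such a flat leaves at infinity. The difficulty is to go back from the geometry to the subgroup.

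What is known about this depends on the rank.
\begin{description}
\item[$n=0$.] By Stallings' theorem \cite{St}, a finitely generated group is coarsely separated by a bounded set if and only if it splits over a finite subgroup.
\item[$n=1$.] Papasoglu \cite{Pa} proved that a one-ended finitely presented group, other than a virtual surface group, is separated by a quasi-line if and only if it splits over a two-ended subgroup. For CAT(0) groups there is also a boundary criterion, due to Papasoglu and Swenson \cite{PS}.
\item[$n\geq 2$.] If the separating set is already a virtually polycyclic subgroup, the algebraic torus theorem of Dunwoody and Swenson \cite{DS} applies. Otherwise the general results need further hypotheses. Mosher, Sageev and Whyte \cite{MSW} start from graphs of Poincar\'e duality groups. Vavrichek \cite{Va} assumes three deep complementary components and a non-crossing condition. The splitting theorem of Margolis \cite{Ma} assumes three components which are essential in a homological sense.
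\end{description}
Bensaid, Genevois and Tessera \cite{BGT1} proposed to measure a separating set by its volume growth alone. They showed that separation by sets of subexponential growth detects virtual splittings in hyperbolic groups \cite{BGT2} and in right-angled Artin groups \cite{BGT3,BGT4}. They asked whether a group coarsely separated by sets of polynomial growth virtually splits over a subgroup of polynomial growth, and whether an $n$-dimensional separating quasiflat gives a virtual splitting over a virtually abelian subgroup of rank $n$ (\cite{BGT2}, questions 1.6 and 1.7).\\

Our main result (theorem \ref{thm:main}) is that \emph{a CAT(0) group which is not virtually abelian is coarsely separated by sets of growth $O(r^n)$ if and only if it virtually splits over a virtually abelian subgroup of rank at most $n$}. There is no hypothesis on the shape of the sets or on the number of complementary components. Passing to a subgroup of finite index is needed only when $G$ is an extension of a Fuchsian group. This answers both questions for CAT(0) groups, with ``rank at most $n$'' in the second; example \ref{ex:exact} shows that this change is necessary. It follows that the least rank of a virtual abelian splitting is a quasi-isometry invariant of CAT(0) groups (corollary \ref{cor:qi}). The virtually abelian case is covered by \cite{BGT1}. We do not treat separating sets of intermediate growth, so the results of \cite{BGT2,BGT3} are not contained in ours.\\

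The proof follows the minimal cut approach to Stallings' theorem (see \cite{Kr}), which meets three obstacles here:
\begin{itemize}
\item[-] The cuts are infinite, so they have no size to minimize.
\item[-] A separating set need not be periodic in any sense. Even the existence of a flat in $X$ does not force $G$ to contain $\ZZ^2$, by an example of Martelli (see the account in \cite{AH}).
\item[-] A minimizing procedure forgets the original bound on growth. Its output may be thin at a very large scale and thick at every bounded scale, and it is the bounded scales that determine the subgroups one finds.
\end{itemize}
For the first, we weight the edges of a cut by $e^{-|x|/R}$ and let $R\to\infty$. The limits of minimizers form a $G$-invariant family of subsets of the Poisson boundary (section \ref{section:minimal}). They obey the same rules as minimum cuts in a finite graph, which were found by Dinits, Karzanov and Lomonosov \cite{DKL}, extended to nearly minimum cuts by Bencz\'ur \cite{Be}, and applied to ends by Evangelidou and Papasoglu \cite{EP}. For the second, we construct an invariant measure on this family, as Plante \cite{Pl} did for leaves of slow growth. It yields an action on a real tree or on a circle, and from there a subgroup of codimension one (section \ref{section:dichotomy}).

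The third obstacle is where the rank is decided, and it is the subject of section \ref{section:rank}. If $\ZZ^m$ fixes a limit of minimizers, then the minimizers run alongside a large cube in $\ZZ^m$. We show that their translates are too constrained for this to happen in one place only: it has to happen along a whole hypersurface, which costs more than any constant times $R^{m-1}$.

\section{Preliminaries: cuts and random walks.}\label{section:prelim}

\subsection{Separation and codimension.}
Let $G$ be generated by a finite symmetric set $\Sigma$ containing $1$, and put $q=|\Sigma|$. We write $d$ for the word metric, $|x|=d(1,x)$, and $B(r)$ for the ball of radius $r$ about $1$. For $E\subseteq G$, let $\delta E$ be the set of edges of the Cayley graph with exactly one end in $E$.

\begin{defn}[coarse separation, growth \cite{BGT1}] A family $\mathcal{Z}$ of subsets of $G$ \emph{coarsely separates} $G$ if there is $L$ with the following property: for every $D$ there is $Z\in\mathcal{Z}$ such that the complement of the $L$-neighbourhood of $Z$ has two components containing points at distance at least $D$ from $Z$. The family has \emph{growth $O(r^n)$} if there is $C$ such that $|Z\cap xB(r)|\leq Cr^n$ for all $Z\in\mathcal{Z}$, $x\in G$ and $r\geq 1$.
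\end{defn}
The existence of such a family is a quasi-isometry invariant. Separation of a space on which $G$ acts geometrically is understood through an orbit map.

Given $P\leq G$, a set of vertices or edges is \emph{$P$-finite} if it lies in finitely many $P$-orbits. The subgroup $P$ has \emph{codimension one} if there is a $P$-invariant $E\subseteq G$ such that $\delta E$ is $P$-finite, while $E$ and its complement are not. Such a subgroup coarsely separates $G$. An edge group of a non-trivial splitting of $G$, or of a subgroup of finite index in $G$, has codimension one in $G$.

\begin{defn}[tame group] A group is \emph{tame} if it is finitely presented and non-amenable, and all its amenable subgroups are finitely generated, virtually abelian and undistorted.
\end{defn}
A CAT(0) group which is not virtually abelian is tame, by the theorem of Adams and Ballmann \cite{AB} and the flat torus theorem (\cite{BH}, chapter II.7). In a tame group every ascending chain of amenable subgroups stabilizes, because its union is amenable.\\

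\emph{Until section \ref{section:main}, $G$ is tame, $n\geq 0$ is an integer, and $G$ is coarsely separated by a family of growth $O(r^n)$.} Our goal is to find a \emph{good subgroup}, by which we mean a virtually abelian subgroup of codimension one and of rank at most $n$. The letter $C$ denotes positive constants which may change from line to line.

\subsection{The Poisson boundary.}
Let $(w_k)$ be the random walk on $G$ whose steps are right multiplications by uniformly chosen elements of $\Sigma$, and let $\Mk$ be its Markov operator. By Kesten's theorem \cite{Ke}, the norm $\rho$ of $\Mk$ on $\ell^2(G)$ is less than $1$. Hence
\begin{equation}\label{eq:green}
\Ex_x\,\#\{k\,|\,w_k=y\}\leq C\rho^{d(x,y)}.
\end{equation}
Comparing weights at neighbouring points, we also see that
\begin{equation}\label{eq:weighted}
\|\Mk\|\leq\rho e^{\varepsilon/2}\leq\sqrt\rho\quad\mbox{on }\ell^2\big(G,e^{-\varepsilon|x|}\big),\qquad 0<\varepsilon\leq-\log\rho.
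\end{equation}

Let $(\Omega,\nu)$ be the Poisson boundary \cite{KV}, $w_\infty\in\Omega$ the limit of the walk, and $\nu_x=x\nu$ its law when $w_0=x$. Let $\BB$ be the algebra of measurable subsets of $\Omega$ modulo null sets, with the metric $\nu(A\sd A')$. We write $A^\ast$ for the complement of $A$, and call $A$ \emph{proper} if $A,A^\ast\neq\varnothing$. Put
\begin{equation*}
h_A(x)=\nu_x(A),\qquad \psi_A=\min(h_A,1-h_A),\qquad \widehat A=\{x\in G\,|\,h_A(x)>1/2\}.
\end{equation*}
The function $h_A$ is harmonic, $h_{gA}(gx)=h_A(x)$, and $h_A(w_k)\to 1_A(w_\infty)$ almost surely. In particular $\sup h_A=1$ when $A\neq\varnothing$. Harmonicity gives the \emph{Harnack inequality} $h_A(y)\leq q^{d(x,y)}h_A(x)$. We fix $a=1/(4q)$.

\begin{lemma}\label{lemma:basic}
\begin{enumerate}
\item Both ends of an edge of $\delta\widehat A$ satisfy $\psi_A\geq 2a$. Hence a path from a point with $h_A\geq 1/2$ to a point with $h_A\leq 1/2$ contains a point with $\psi_A\geq 2a$.
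\item $A_k\to A$ in $\BB$ if and only if $h_{A_k}\to h_A$ pointwise.
\end{enumerate}
\end{lemma}
\proof{} Part (1.) and the `only if' part of (2.) follow from the Harnack inequality. For the converse, $\nu(A'\sd A)$ is at most
\begin{equation*}
\Ex\big[h_{A'}(1-h_A)+(1-h_{A'})h_A\big](w_j)+\Ex\big|h_A(w_j)-1_A(w_\infty)\big|.
\end{equation*}
For fixed $j$ this depends continuously on finitely many values of $h_{A'}$, and for $A'=A$ it tends to $0$ as $j\to\infty$.\ep

\begin{lemma}[recognizing codimension one]\label{lemma:codim} Let $P\leq G$ be virtually abelian, and suppose $\delta E$ is $P$-invariant and $P$-finite. Suppose each of $E$ and $G\minus E$ contains a point from which the walk, with positive probability, never crosses $\delta E$. Then a subgroup of index at most $2$ in $P$ has codimension one.

In particular, if $P$ fixes a proper $A\in\BB$ and $\{\psi_A\geq 2a\}$ is $P$-finite, then $P$ has codimension one.
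\end{lemma}
\proof{} A subgroup of index at most $2$ preserves $E$. Since $P$ is undistorted, a $P$-finite set has polynomial growth, so by (\ref{eq:green}) the walk visits it only finitely often. Thus neither $E$ nor its complement is $P$-finite. For the last statement take $E=\widehat A$. The walk eventually stays in $E$ when $w_\infty\in A$, and outside $E$ otherwise, so the Markov property provides the two points.\ep

\subsection{Weighted cuts.}
Let $R$ be a large integer, and let $|e|$ be the distance from $1$ to the edge $e$. Define
\begin{equation*}
\|E\|_R=\sum_{e\in\delta E}e^{-|e|/R}.
\end{equation*}
If this is finite, then by (\ref{eq:green}) the walk crosses $\delta E$ only finitely often. The event that it eventually stays in $E$ is then an element $\partial E\in\BB$. The map $\partial$ commutes with Boolean operations and with the action of $G$. The \emph{cost} of $A\in\BB$ at scale $R$ is
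\begin{equation*}
c_R(A)=\inf\big\{\|E\|_R\,\big|\,\partial E=A\big\}\in[0,\infty].
\end{equation*}
Two elements $A,A'$ have four \emph{corners}: $A\cap A'$, $A\cap A'^\ast$, $A^\ast\cap A'$ and $A^\ast\cap A'^\ast$. They \emph{cross} if all four are non-empty, and are \emph{nested} otherwise. In the same way three elements have eight \emph{octants}. The \emph{parity} of an octant is the parity of the number of complements used to form it. Clearly $c_R(A^\ast)=c_R(A)$, and
\begin{align}
c_R(gA)&\leq e^{|g|/R}c_R(A),\label{eq:translate}\\
c_R(A\cap A')+c_R(A\cup A')&\leq c_R(A)+c_R(A'),\label{eq:two}\\
c_R(Y_1)+\ldots+c_R(Y_4)&\leq c_R(A_1)+c_R(A_2)+c_R(A_3),\label{eq:three}
\end{align}
where $Y_1,\ldots,Y_4$ are the octants of $A_1,A_2,A_3$ of one parity. These are checked edge by edge. For (\ref{eq:three}), an edge cut by exactly $j$ of the three sets is counted on the left once if $j$ is odd, at most twice if $j=2$, and not at all if $j=0$.

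\begin{lemma}\label{lemma:estimates} Suppose $\|E\|_R<\infty$ and $A=\partial E$. Then
\begin{equation}\label{eq:l2}
\sum_{x\in G}e^{-|x|/R}\,\psi_A(x)^2\leq C\|E\|_R.
\end{equation}
For every abelian $P\leq G$ there is a constant $C_P$ such that
\begin{equation}\label{eq:l1}
\sum_{p\in P\cap B(R)}\big|1_E(p)-h_A(p)\big|\leq C_P\|E\|_R.
\end{equation}
\end{lemma}
\proof{} We have $\psi_A\leq|1_E-h_A|$, and $1_E-h_A=\sum_k\Mk^k f$ with $f=(1-\Mk)1_E$. The function $f$ is bounded by $1$ and supported on the ends of edges of $\delta E$. So (\ref{eq:l2}) follows from (\ref{eq:weighted}).

By (\ref{eq:green}), $|1_E(p)-h_A(p)|\leq C\sum_{e\in\delta E}\rho^{d(p,e)}$. For $|p|\leq R$ and $R$ large we have $\rho^{d(p,e)/2}\leq Ce^{-|e|/R}$. Since $P$ is undistorted, $\sum_{p\in P}\rho^{d(p,e)/2}$ is bounded independently of $e$. This gives (\ref{eq:l1}).\ep

\section{Minimal cuts at infinity.}\label{section:minimal}

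\subsection{Cheap cuts.}
Define
\begin{equation*}
\lambda_R=\inf\big\{c_R(A)\,\big|\,\psi_A(1)\geq a\big\}.
\end{equation*}
By (\ref{eq:translate}),
\begin{equation}\label{eq:lower}
\psi_A(x)\geq a\quad\Rightarrow\quad c_R(A)\geq e^{-|x|/R}\lambda_R.
\end{equation}

\begin{lemma}\label{lemma:lambda} $C^{-1}\leq\lambda_R\leq CR^n$.
\end{lemma}
\proof{} The lower bound follows from (\ref{eq:l2}). For the upper bound, take $D$ large in the definition of coarse separation. Let $E$ be one of the two components, and let $x\in E$, $y\notin E$ be the two points far from $Z$. The set $\delta E$ has growth $O(r^n)$, with a constant independent of $D$. So $\|E\|_R=O(R^n)$. By (\ref{eq:green}), if $D$ is large then the walk from $x$ or from $y$ crosses $\delta E$ with probability less than $1/3$. By lemma \ref{lemma:basic}, a fixed translate $A$ of $\partial E$ has $\psi_A(1)\geq a$.\ep

\begin{defn}[cheap, visible] At scale $R$, an element $A\in\BB$ is \emph{cheap} if $c_R(A)\leq 1.05\,\lambda_R$. It is \emph{visible} if $h_A(x)\geq 1/2$ for some $x\in B(R/5)$.
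\end{defn}

\begin{lemma}[three cheap cuts]\label{lemma:three} Let $A_1,A_2,A_3$ be cheap.
\begin{enumerate}
\item The four octants of a given parity are not all visible.
\item If an octant $Y$ is not visible, then $h_Y\leq CR^n\rho^{R/10}$ on $B(R/10)$.
\end{enumerate}
\end{lemma}
\proof{} Suppose four disjoint elements are visible. Each of them has $h\geq 1/2$ at one point of $B(R/5)$ and $h\leq 1/2$ at another. By lemma \ref{lemma:basic} and (\ref{eq:lower}), each costs at least $e^{-1/5}\lambda_R$. Since $4e^{-1/5}>3\cdot 1.05$, this contradicts (\ref{eq:three}).

For (2.), we have $h_Y=\psi_Y$ on $B(R/5)$. So on $B(R/10)$ we have $h_Y=\Mk^k(\psi_Y1_{B(R/5)})$ with $k=\lfloor R/10\rfloor$. Now use (\ref{eq:three}), (\ref{eq:l2}) and lemma \ref{lemma:lambda} to bound the $\ell^2$-norm of $\psi_Y1_{B(R/5)}$.\ep

\subsection{Passing to the limit.}
Fix a non-principal ultrafilter $\omega$ on $\NN$. Limits in $R$ are taken along $\omega$, and `for almost all $R$' refers to $\omega$. If $A_R\to A$ and $A$ is proper, then $\psi_A(x)\geq 2a$ for some $x$. So (\ref{eq:lower}) gives
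\begin{equation}\label{eq:liminf}
\lim c_R(A_R)/\lambda_R\geq 1.
\end{equation}

\begin{defn}[minimal cut, lift] A proper $A\in\BB$ is a \emph{minimal cut} if there is a sequence $A_R\to A$ with $\lim c_R(A_R)/\lambda_R=1$. Such a sequence is a \emph{lift} of $A$. The set of minimal cuts is denoted by $\MM$.
\end{defn}
By a diagonal argument, a proper $A$ lies in $\MM$ if and only if for every $\eta>0$, for almost all $R$, there is $A'$ with $\nu(A\sd A')<\eta$ and $c_R(A')\leq(1+\eta)\lambda_R$. Hence $\MM$ is closed in the set of proper elements. It is invariant under $G$ and under complementation.

\begin{lemma}\label{lemma:rules} The family $\MM$ has the following properties.
\begin{description}
\item[$\mathbf{(M1)}$] The corners of two crossing minimal cuts are minimal cuts.
\item[$\mathbf{(M2)}$] Three minimal cuts have an empty octant of each parity.
\item[$\mathbf{(M3)}$] The intersection and the union of two lifts of $A$ are lifts of $A$.
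\end{description}
\end{lemma}
\proof{} $\mathbf{(M1)}$ and $\mathbf{(M3)}$ follow from (\ref{eq:two}) and (\ref{eq:liminf}). A sequence converging to a non-empty element is visible for almost all $R$, so $\mathbf{(M2)}$ follows from lemma \ref{lemma:three}.\ep

\subsection{An invariant measure.}
\begin{prop}\label{prop:measure} There is a non-zero $G$-invariant Borel measure $\mu$ on $\MM$ such that:
\begin{enumerate}
\item $\mu\{A\,|\,\psi_A(1)\geq t\}<\infty$ for every $t>0$;
\item if $\pi$ is the representation of $G$ on $L^2(\mu)$ and $\theta$ is a finitely supported probability measure on $G$, then $\|\pi(\theta)\|$ is at most the norm of $\theta$ in the regular representation.
\end{enumerate}
\end{prop}
\proof{} Let $\mathcal H$ be the space of harmonic functions $G\to[0,1]$, other than the constants $0$ and $1$, with the topology of pointwise convergence. It is locally compact, and is exhausted by the compact sets $K_t=\{h\,|\,t\leq h(1)\leq 1-t\}$. By lemma \ref{lemma:basic}, we may regard the proper elements of $\BB$ as a subspace of $\mathcal H$.

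Choose $A_R$ with $\psi_{A_R}(1)\geq a$ and $c_R(A_R)\leq(1+1/R)\lambda_R$. Write $\psi=\psi_{A_R}$, and put
\begin{equation*}
\varphi(x)=e^{-|x|/\sqrt R},\qquad N_R=\sum_x\varphi(x)\psi(x)^2,\qquad \mu_R=\frac{1}{N_R}\sum_x\varphi(x)\,\delta_{x^{-1}A_R}.
\end{equation*}
Here $a^2\leq N_R<\infty$ and $\mu_R(K_t)\leq t^{-2}$. Let $\mu$ be the vague limit of the $\mu_R$. It is finite on each $K_t$. It is $G$-invariant, because $\varphi(xg)/\varphi(x)\to 1$ uniformly in $x$.

To see that $\mu\neq 0$, note that $\psi$ is harmonic at $x$ unless $h_{A_R}-1/2$ takes both signs on $x\Sigma$. In that case $\psi(x)\geq 2a$. By (\ref{eq:weighted}),
\begin{equation*}
N_R\leq C\sum_x\varphi(x)\big((1-\Mk)\psi(x)\big)^2\leq C\sum_{\psi(x)\geq 2a}\varphi(x).
\end{equation*}
So $\mu(K_{2a})\geq 1/C$.

For (2.), let $f$ be continuous with compact support, and put
\begin{equation*}
F(x)=(\varphi(x)/N_R)^{1/2}\,|f(x^{-1}A_R)|.
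\end{equation*}
The norm of $f$ in $L^2(\mu_R)$ is $\|F\|_2$. The norm of $\pi(\theta)f$ is at most $1+o(1)$ times the $\ell^2$-norm of $x\mapsto\sum_g\theta(g)F(xg)$. Passing to the limit gives (2.).

It remains to show that $\mu$ is carried by $\MM$. Applying (2.) to the law of $w_k$ and the indicator of $K_t$ gives
\begin{equation*}
\int_{K_t}\mathrm{Prob}\big(t\leq h(w_k)\leq 1-t\big)\,d\mu(h)\leq\rho^k\mu(K_t).
\end{equation*}
Sum over $k$ and let $t\to 0$. We find that, for $\mu$-almost every $h$, the limit of $h(w_k)$ is almost surely $0$ or $1$. So $h=h_A$ for a proper $A$. Finally, by (\ref{eq:l2}) the points with $|x|>R^{2/3}$ contribute at most $Ct^{-2}R^ne^{-R^{1/6}/2}$ to $\mu_R(K_t)$, and this tends to $0$. Hence, if $h_A$ is in the support of $\mu$, every neighbourhood of $A$ contains, for almost all $R$, some $x^{-1}A_R$ with $|x|\leq R^{2/3}$. Such a translate costs $(1+o(1))\lambda_R$, so $A\in\MM$.\ep\\

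By Kesten's criterion, part (2.) implies:
\begin{cor}\label{cor:amenable} A subgroup of $G$ fixing a non-zero vector of $L^2(\mu)$ is amenable, and hence virtually abelian.\ep
\end{cor}
We denote by $\WW$ the support of $\mu$ in $\MM$.

\section{Bounds on the rank.}\label{section:rank}
Nothing proved so far bounds the growth of the set $\{\psi_A\geq a\}$ for $A\in\MM$. A lift of $A$ agrees with $A$ only on a ball whose radius may be negligible compared with $R$. In this section we transfer information from that ball to the scale $R$.

\subsection{The stabilizer of a minimal cut.}
\begin{thm}[rank bound]\label{thm:rank} If a subgroup $P\cong\ZZ^m$ of $G$ fixes some $A\in\MM$, then $m\leq n$.
\end{thm}
\proof{} Otherwise we may assume $m=n+1$. Write $P$ additively, with basis $e_1,\ldots,e_m$, and let $Q_s\subset P$ be the cube $[-s,s]^m$. Fix a lift $(A_R)$ of $A$. Let $r=\lfloor\varepsilon R\rfloor$, with $\varepsilon>0$ fixed so that $Q_{5r}\subseteq B(R/25)$. Then $\lambda_R=O(r^{m-1})$. A \emph{line in direction $i$} is a non-empty intersection of $Q_r$ with a coset of $\ZZ e_i$. There are $(2r+1)^{m-1}$ lines in each direction.

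We shall choose constants $C_1,\theta,J,L,k$, in this order, and then choose $R$ in a suitable member of $\omega$.

\paragraph{Step 1: two subsets of $P$.}
For $\xi\in\Omega$, put
\begin{equation*}
S_\xi=\{p\in P\,|\,\xi\in pA_R\}.
\end{equation*}
Thus $t\xi\in pA_R$ if and only if $p-t\in S_\xi$. Choose $E$ with $\partial E=A_R$ and $\|E\|_R\leq 2\lambda_R$, and let $S_0$ be the set of $p\in P$ whose inverse lies in $E$. By (\ref{eq:l1}), the expected size of $(S_\xi\sd S_0)\cap Q_{5r}$ is $O(r^{m-1})$. Moreover, $S_0$ has only $O(r^{m-1})$ boundary points in $Q_{5r}$, since each of them is within bounded distance of an edge of $\delta E$.

Put $A_R^-=\bigcap_{t\in Q_L}tA_R$ and $A_R^+=\bigcup_{t\in Q_L}tA_R$. By $\mathbf{(M3)}$ these are lifts of $A$. Let $U=\{0,\pm e_1,\ldots,\pm e_m\}$, and consider the list of elements
\begin{equation*}
pA_R\quad(p\in Q_{5r}),\qquad sA_R^{\pm}\quad(s\in U).
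\end{equation*}
All are cheap, since $e^{1/25}<1.05$. Call $\xi$ \emph{generic} if no $t\xi$ with $t\in Q_{5r}$ lies in an octant of three members of the list which is not visible. Only polynomially many conditions are involved, so by lemma \ref{lemma:three}(2.) the probability that $\xi$ is generic tends to $1$.

Since $P$ fixes $A$, the probability that $Q_k\subseteq S_\xi$ tends to $\nu(A)$, and the probability that $Q_k\cap S_\xi=\varnothing$ tends to $\nu(A^\ast)$. By Markov's inequality we may therefore choose generic points $\xi,\xi'$ such that the sets $S=S_\xi$ and $S'=S_{\xi'}$ satisfy the following.
\begin{itemize}
\item[-] $Q_k\subseteq S$ and $Q_k\cap S'=\varnothing$.
\item[-] Call $p$ \emph{irregular} if $p\in S\sd S'$, or if for some $i$ exactly one of $p$ and $p+e_i$ lies in $S$. Then $Q_{3r}$ contains at most $C_1(2r+1)^{m-1}$ irregular points.
\end{itemize}
The constant $C_1$ does not depend on $L$ or $k$. Call $t\xi$ and $t\xi'$, for $t\in Q_{5r}$, the \emph{test points}. By lemma \ref{lemma:three}(1.):
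\begin{quote}
$(\star)$ For any three members of the list and either parity, some octant of that parity contains no test point.
\end{quote}

\paragraph{Step 2: $S$ is wide.}
Let $T=\{p\,|\,p+Q_L\subseteq S\}=\{p\,|\,\xi\in pA_R^-\}$. We claim that, in some direction, $T$ meets a proportion at least $\gamma$ of the lines, where $\gamma>0$ depends only on $m$.

Among the sets $sA_R^-$, $s\in U$, choose a minimal subfamily whose union contains the same test points as the union of them all. All these sets contain $\xi$, as $k>L$. If the subfamily had three members, each of the three would contain a test point missing from the other two. Together with $\xi$, these points would contradict $(\star)$. So the subfamily is $\{vA_R^-,v'A_R^-\}$ for some $v,v'\in U$. Applying this to the test point $(s-x)\xi$, we get
\begin{equation}\label{eq:rule}
x\in T\cap Q_r,\ s\in U\quad\Rightarrow\quad x-s+v\in T\ \mbox{ or }\ x-s+v'\in T.
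\end{equation}
Let $\Pi$ be a coordinate subgroup containing $v$ and $v'$, of rank $2$ if they are independent and of rank $1$ otherwise. Put $r'=\lfloor r/2m\rfloor$. Start at $0\in T$ and use (\ref{eq:rule}) with $s\notin\Pi$. In at most $(m-1)r'$ steps we reach a point of $T$ in any given coset of $\Pi$ that meets $Q_{r'}$. If $\Pi$ has rank $1$, this proves the claim. If it has rank $2$, continue for $r'$ steps with $s=0$. This gives a monotone staircase in $T$ inside each of these cosets. A staircase meets at least $r'/2$ lines in one of the two directions of $\Pi$, and the claim follows.

The same argument, using the complement of $A_R^+$ and the point $\xi'$, proves the claim for $T'=\{p\,|\,(p+Q_L)\cap S'=\varnothing\}$.

\paragraph{Step 3: many lines pass through the boundary of $S$.}
Fix $\theta<\gamma/6m$ and an integer $J\geq C_1/\theta$, and put $L=(J+2)^2$. In each direction, a proportion at most $\theta$ of the lines contain more than $J$ irregular points.

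Consider any other line, in direction $i$ say. Its irregular points divide it into at most $J+1$ intervals. Each interval lies in $S\cap S'$ or is disjoint from $S\cup S'$. Call an interval \emph{long} if it has at least $J+2$ points. At most $L$ points of the line lie outside long intervals. If all long intervals lie in $S\cap S'$, call the line \emph{full}; if none does, call it \emph{empty}. An empty line does not meet $T$, and a full line does not meet $T'$.

If the line is neither full nor empty, take two consecutive long intervals of opposite kinds. Some residue class modulo $J+1$ contains no irregular point of the line. Following it from one interval to the other, we find $u=\pm(J+1)e_i$ and a point $y$ of the line which, together with points $x$ and $z$ chosen in the two intervals within $3L$ of $y$, satisfy
\begin{equation}\label{eq:marker}
x,\ x-u,\ y\in S\cap S',\qquad y-u,\ z,\ z-u\notin S\cup S'.
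\end{equation}
We call $y$ a \emph{marker} of \emph{type} $(u,\,y-x,\,y-z)$. The number of types is bounded in terms of $J$ and $m$.

We claim that, in some direction, a proportion at least $\theta$ of the lines contain a marker. Suppose not. Then two random points of a random line in a given direction are separated by $S$ with probability at most $2\theta+o(1)$. Two random points of $Q_r$ are joined by changing one coordinate at a time. So the density $\beta$ of $S$ in $Q_r$ satisfies $2\beta(1-\beta)\leq 3m\theta$. If $\beta\leq 1/2$, then $\beta\leq 3m\theta$, so in each direction the proportion of full lines is at most $4m\theta$. The proportion of lines which are not empty is then at most $6m\theta<\gamma$, contradicting step 2 for $T$. If $\beta\geq 1/2$, we contradict step 2 for $T'$ in the same way.

Hence there are at least $\gamma'r^{m-1}$ parallel lines containing markers of one and the same type, where $\gamma'>0$ does not depend on $k$.

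\paragraph{Step 4: markers move the cube $Q_k$.}
Take $k>3L$. Let $y,y'$ be markers of the same type, with $u,x,z$ attached to $y$ as above. Put
\begin{equation*}
A_2=yA_R,\qquad A_3=(y'-u)A_R.
\end{equation*}
By (\ref{eq:marker}), the two test points $t\xi$ and $t\xi'$ lie in $A_2\cap A_3$ for $t=y-x$, in $A_2\cap A_3^\ast$ for $t=0$, and in $A_2^\ast\cap A_3^\ast$ for $t=y-z$. In all three cases $t\in Q_k$, so $t\xi\in A_R$ and $t\xi'\notin A_R$. Thus six of the octants of $A_R,A_2,A_3$ contain test points. By $(\star)$, the remaining corner $A_2^\ast\cap A_3$ contains none. This means that, for $p\in Q_{3r}$,
\begin{equation*}
p\in S\Rightarrow p+(y-y')+u\in S,\qquad p\in S'\Rightarrow p+(y-y')+u\in S'.
\end{equation*}
The same holds with $y$ and $y'$ interchanged.

Now let $p\in Q_{k-J-1}$. Since $p-u\in S$, we get $p+(y-y')\in S$. If $p+(y-y')$ were in $S'$, then $p+u$ would be in $S'$, which it is not. Therefore
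\begin{equation*}
(y-y')+Q_{k-J-1}\subseteq S\minus S'.
\end{equation*}
Fix $y'$, and let $y$ run over one marker on each of the parallel lines of step 3. We obtain at least $(k-J)\gamma'r^{m-1}$ irregular points in $Q_{3r}$. For large $k$ this contradicts step 1.\ep

\begin{cor}\label{cor:atom} If $\mu$ has an atom, then $G$ has a good subgroup.
\end{cor}
\proof{} Let $A$ be an atom and $P$ its stabilizer. By corollary \ref{cor:amenable} and theorem \ref{thm:rank}, $P$ is virtually abelian of rank at most $n$. By proposition \ref{prop:measure}(1.), only finitely many translates $x^{-1}A$ satisfy $\psi_{x^{-1}A}(1)\geq 2a$. So $\{\psi_A\geq 2a\}$ is $P$-finite, and lemma \ref{lemma:codim} applies.\ep

\subsection{Subgroups with a large centralizer.}
The next lemma will be needed for the fibre of a surface piece. Such a fibre has to be bounded in rank by $n-1$ rather than $n$.

\begin{lemma}\label{lemma:centralizer} Let $N\cong\ZZ^n$ be a subgroup of $G$, and let $f,f'\in G$ centralize $N$. Let $\OO$ be the set of $A\in\MM$ such that $A,fA,f^2A$ are pairwise disjoint and $A^\ast,f'A^\ast,f'^2A^\ast$ are pairwise disjoint. Then $\mu(\OO)<\infty$, and there is $K$ such that, for every $A\in\MM$, the set $\{g\,|\,gA\in\OO\}$ lies in at most $K$ cosets $Ng$.
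\end{lemma}
\proof{} Put $t=q^{-2\max(|f|,|f'|)}/6$. For $A\in\OO$, disjointness and the Harnack inequality give $\psi_A(1)\geq t$. So $\mu(\OO)<\infty$.

Let $(A_R)$ be a lift of some $A\in\OO$. Three octants of $A_R,fA_R,f^2A_R$ converge to $A$, $fA$ and $f^2A$, and so are visible. By lemma \ref{lemma:three}, the intersection of the three sets is not visible. Hence, for $p\in N\cap B(R/5)$, there is $i\in\{0,1,2\}$ with $1-h_{A_R}(f^{-i}p)>1/6$. Since $f^{-i}p=pf^{-i}$ is within $2|f|$ of $p$, we get $1-h_{A_R}(p)\geq t$. Arguing likewise with $f'$, we conclude that $\psi_{A_R}\geq t$ on $N\cap B(R/5)$.

Now let $(A_R)$ be a lift of any $A\in\MM$, and suppose $g_1A,\ldots,g_KA\in\OO$, with the cosets $Ng_j$ distinct. Then $\psi_{A_R}\geq t$ on the disjoint sets $g_j^{-1}(N\cap B(R/5))$. Each has at least $R^n/C$ elements and lies in $B(R)$. By (\ref{eq:l2}) and lemma \ref{lemma:lambda}, $K$ is bounded.\ep

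\section{Trees and circles.}\label{section:dichotomy}
We now distinguish two cases, according to whether or not $\WW$ contains a crossing pair.

\subsection{Nested families.}
In this paragraph we assume the elements of $\WW$ are pairwise nested.

\begin{lemma}\label{lemma:finite orbits} If $P\leq G$ preserves a subset of $\WW$ of finite measure, then almost every element of that subset has a finite $P$-orbit.
\end{lemma}
\proof{} Call the subset $\mathcal J$. For $g\in P$, the set $\{A\in\mathcal J\,|\,gA\subsetneq A\}$ is $g$-invariant. So the positive function $\nu(A)-\nu(gA)$ has integral zero over it, and the set is null. Thus almost no orbit contains two distinct elements comparable under inclusion. On the other hand, by nestedness, $\WW$ is covered by countably many open sets $V$ in which any two elements are comparable. Almost every orbit meets such a $V$ at most once, so $\int_{V\cap\mathcal J}|PA|\,d\mu(A)\leq\mu(\mathcal J)<\infty$.\ep\\

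The sets $\widehat A$, $A\in\WW$, are pairwise nested subsets of $G$. Indeed, an inclusion or disjointness of $A$ and $A'$ passes to $\widehat A$ and $\widehat{A'}$. If $A\cup A'=\Omega$ and $A\cap A'\neq\varnothing$, then $h_A+h_{A'}>1$, so $\widehat A\cup\widehat{A'}=G$. Define
\begin{equation*}
d_\mu(x,y)=\mu\big\{A\,\big|\,\widehat A\mbox{ separates }x\mbox{ from }y\big\}.
\end{equation*}
This is finite by lemma \ref{lemma:basic} and proposition \ref{prop:measure}. On a finite subset of $G$ the sets $\widehat A$ induce nested partitions. These partitions are the edges of a finite tree, whose edge lengths are their measures and whose metric is $d_\mu$. So $(G,d_\mu)$ spans a real tree $T$, on which $G$ acts by isometries. We regard elements of $G$ as points of $T$.

\begin{lemma}\label{lemma:tree} The orbits of $G$ in $T$ are unbounded. The pointwise stabilizer of a non-degenerate arc is virtually abelian of rank at most $n$.
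\end{lemma}
\proof{} The function $\psi_A$ is superharmonic, and $\Ex\psi_A(w_k)\to 0$. By invariance, $\int\Ex\psi_A(w_k)\,d\mu$ does not depend on $k$. Dominated convergence therefore forces $\int\psi_A(1)\,d\mu=\infty$. The probability that $\widehat A$ separates $1$ from $w_k$ tends to $\psi_A(1)$. So $\Ex\,d_\mu(1,w_k)\to\infty$ by Fatou's lemma.

Let $P$ fix an arc $I$. Shrinking $I$, we may assume $I\subseteq[x,y]$ with $x,y\in G$. Put $b(A)=1_{\widehat A}(x)-1_{\widehat A}(y)$. For $g\in P$,
\begin{equation*}
2\langle\pi(g)b,b\rangle=d_\mu(x,gy)+d_\mu(gx,y)-d_\mu(x,gx)-d_\mu(y,gy)\geq 2|I|,
\end{equation*}
because $[x,y]$ and $[gx,gy]$ traverse $I$ in the same direction. Hence the element of least norm in the closed convex hull of $\pi(P)b$ is a non-zero fixed vector. So $P$ is virtually abelian, and it preserves a set of finite positive measure. By lemma \ref{lemma:finite orbits}, a subgroup of finite index in $P$ fixes a minimal cut, and theorem \ref{thm:rank} applies.\ep

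\begin{lemma}\label{lemma:fibre} Suppose $N\cong\ZZ^n$ is centralized by two hyperbolic isometries $f,f'\in G$ of $T$ with disjoint axes. Then $G$ has a good subgroup.
\end{lemma}
\proof{} Let $I$ be the bridge between the two axes. Let $T_1$ and $T_2$ be the subtrees of points projecting to its ends on the axes of $f'$ and $f$, respectively. Choose $x\in G\cap T_1$ and $y\in G\cap T_2$, for instance high powers of $f'$ and of $f$. After replacing $f,f'$ by powers, we have
\begin{equation*}
F_1=\{x,f'^{\pm 1}y,f'^{\pm 2}y\}\subset T_1,\qquad F_2=\{y,f^{\pm 1}x,f^{\pm 2}x\}\subset T_2.
\end{equation*}
The set of $A$ for which $\widehat A$ separates $F_1$ from $F_2$ has measure at least $|I|>0$. By symmetry we may assume that $F_1\subseteq\widehat A$ and $F_2\cap\widehat A=\varnothing$ on a set of positive measure.

We claim every such $A$ lies in the set $\OO$ of lemma \ref{lemma:centralizer}. Write $A_i=f^iA$ and $z_i=f^ix$ for $i=0,1,2$. For $i\neq j$ we have
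\begin{equation*}
h_{A_i}(z_i)\geq 1/2\geq h_{A_j}(z_i)\quad\mbox{and}\quad h_{A_i}(z_i)>h_{A_j}(z_i).
\end{equation*}
So no $A_i$ contains another. If two of them covered $\Omega$, then evaluation at the third point would show them to be complementary. The third set, being nested with them, would then be comparable with one of them. So the $A_i$ are pairwise disjoint. The same argument applies to $A_i=f'^iA^\ast$ and $z_i=f'^iy$.

Thus $0<\mu(\OO)<\infty$, and $N$ preserves $\OO$. By lemma \ref{lemma:finite orbits}, after passing to a subgroup of finite index, $N$ fixes every element of a set $\OO'\subseteq\OO$ of positive measure. By invariance and lemma \ref{lemma:centralizer},
\begin{align*}
\int_{\OO'}\#\{Ng\,|\,\psi_A(g)\geq 2a\}\,d\mu(A)&=\sum_{Ng}\mu\{A\,|\,\psi_A(1)\geq 2a,\ gA\in\OO'\}\\
&\leq K\mu\{A\,|\,\psi_A(1)\geq 2a\}<\infty.
\end{align*}
So $\{\psi_A\geq 2a\}$ is $N$-finite for some $A\in\OO'$, and $N$ is good by lemma \ref{lemma:codim}.\ep

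\begin{prop}\label{prop:nested} If $\WW$ is nested, then $G$ has a good subgroup.
\end{prop}
\proof{} We apply Guirardel's structure theorem (\cite{Gui}, theorem 5.1) to the minimal subtree $T_0$ of $T$. The theorem concerns a non-trivial minimal action of a finitely generated group on a real tree. It assumes the ascending chain condition on arc stabilizers, and that the stabilizer of an unstable arc is finitely generated and is not conjugate to a proper subgroup of itself. All of this holds here, since $G$ is tame and arc stabilizers are amenable. The conclusion is that $G$ splits over the stabilizer of an unstable arc or of an infinite tripod, or else $T_0$ is a graph of actions whose vertex actions $G_Y\curvearrowright Y$ are of three kinds. Writing $N_Y$ for the kernel of such an action, these are:
\begin{description}
\item[simplicial:] $Y$ is a simplicial tree;
\item[axial:] $Y$ is a line, and $G_Y$ has dense orbits;
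\item[Seifert:] the action of $G_Y/N_Y$ is dual to an arational measured foliation on a compact $2$-orbifold.
\end{description}
In the first alternative the edge group is good, by lemma \ref{lemma:tree}. The same is true if a simplicial $Y$ contains an edge, for then $G$ splits over a group which fixes an arc, up to index $2$.

Otherwise let $Y$ be a non-degenerate vertex tree. By lemma \ref{lemma:tree}, $\rk N_Y\leq n$. If $Y\neq T_0$, the skeleton of the graph of actions gives a non-trivial splitting of $G$ over the stabilizer $P$ in $G_Y$ of a point of $Y$.

If $Y$ is a line, then $G_Y$ is amenable, so $Y\neq T_0$. Here $N_Y$ has index at most $2$ in $P$, so $P$ is good.

Suppose $Y$ is of Seifert type and not a line. Then point stabilizers in $G_Y/N_Y$ are virtually cyclic, and there are hyperbolic elements $f,f'\in G_Y$ with disjoint axes. The groups $\langle N_Y,f\rangle$ and $\langle N_Y,f'\rangle$ are amenable, hence virtually abelian. So powers of $f$ and $f'$ centralize a free abelian subgroup of finite index in $N_Y$. If $\rk N_Y=n$, we are done by lemma \ref{lemma:fibre}. So assume $\rk N_Y\leq n-1$. If $Y\neq T_0$, then $P$ is good. If $Y=T_0$, then $G/N_Y$ is virtually a free group or a closed surface group. It virtually splits over a trivial or cyclic subgroup, whose preimage in $G$ is good.\ep

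\subsection{Crossing families.}
Now suppose $\WW$ contains a crossing pair. A \emph{component} is a connected component, with more than one element, of the graph on $\WW$ defined by crossing. Crossing is an open condition, so components are open in $\WW$ and have positive measure. Fix a component $\CC$, and let $H$ be its stabilizer in $G$.

A \emph{model} of a family in $\BB$ assigns to each member an arc of $\TT=\RR/\ZZ$, so that the $\nu$-measure of every finite Boolean combination of members is the length of the same combination of arcs. The following is the circular structure of \cite{DKL}; we include a proof.

\begin{lemma}[the circle]\label{lemma:circle} The family $\CC$ has a model, unique up to an isometry of $\TT$. Every arc joining two distinct endpoints of the model represents a minimal cut.
\end{lemma}
\proof{} We add one element at a time. Suppose a finite connected family $\mathcal F\subseteq\CC$ has a unique model. Suppose its endpoints cut $\TT$ into \emph{blocks} $P_1,\ldots,P_l$, $l\geq 4$, which represent the atoms of the algebra generated by $\mathcal F$, and that every proper union of consecutive blocks represents a minimal cut. For a crossing pair this is true by $\mathbf{(M1)}$.

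Let $A\in\CC$ cross a member of $\mathcal F$. There are no four blocks, in cyclic order, which meet $A,A^\ast,A,A^\ast$ respectively. Otherwise $A$, the union of the blocks from the first to the second, and the union from the second to the third would violate $\mathbf{(M2)}$. So if no block meets both $A$ and $A^\ast$, then $A$ is a union of consecutive blocks.

Suppose $P_1$ meets both. Then no three of $P_2,\ldots,P_l$, in this order, meet $A,A^\ast,A$ or meet $A^\ast,A,A^\ast$. Both $A$ and $A^\ast$ meet $P_2\cup\ldots\cup P_l$, as $A$ crosses a member of $\mathcal F$. Since $l-1\geq 3$, this list consists, up to reversal, of blocks contained in $A$, then at most one block meeting both, then blocks contained in $A^\ast$. So $A$ can be represented by an arc. The arc is unique: at most two blocks are cut, and its position in each is determined by the neighbouring blocks.

Let $s,t$ be the ends of the new arc. There are old endpoints on both sides of the chord $st$. So each old endpoint $z\neq s,t$ is an end of an old chord crossing $st$. By $\mathbf{(M1)}$, the arcs from $z$ to $s$ and to $t$ represent minimal cuts. This completes the induction. By uniqueness, the models of the finite connected subfamilies fit together.\ep\\

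Let $\Theta\subseteq\TT$ be the closure of the set of endpoints. A \emph{gap} is a component of $\TT\minus\Theta$. By an \emph{arc of $\CC$} we mean an arc with distinct ends in $\Theta$, or the element of $\BB$ it represents. Since $\MM$ is closed, \emph{all arcs of $\CC$, and in particular all gaps, are minimal cuts}.

The lemma holds for any probability measure equivalent to $\nu$. For $h\in H$, the measure $A\mapsto\nu(hA)$ has two models. One sends $A$ to the arc of $hA$. The other is obtained from the given model by reparametrizing $\TT$, affinely on the gaps. By uniqueness, there is a homeomorphism of $\TT$, affine on each gap, carrying the arc of $A$ to the arc of $hA$ for all $A\in\CC$. It is unique, since the two ends of an arc are told apart by a crossing arc. Thus $H$ acts on $\TT$. The kernel $K$ fixes every element of $\CC$, so it is virtually abelian by corollary \ref{cor:amenable}.

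We view members of $\CC$ as chords. For $I,J\subseteq\TT$, let $\mu(I,J)$ be the measure of the set of members of $\CC$ with one end in $I$ and the other in $J$. By proposition \ref{prop:measure}(1.), for every $t>0$ the chords having length at least $t$ on both sides have finite total measure.

\begin{lemma}\label{lemma:chords}
\begin{enumerate}
\item If $s\neq t$ and both open arcs $(s,t)$ and $(t,s)$ meet $\Theta$, then $\mu\big((s,t),(t,s)\big)>0$.
\item An element of $H$ which preserves orientation and fixes three points of $\Theta$ lies in $K$.
\end{enumerate}
\end{lemma}
\proof{} If no member of $\CC$ had an end in each open arc, then each member would lie in $[s,t]$ or in $[t,s]$, and $\CC$ would be disconnected. Having an end in each arc is an open condition, so (1.) follows.

For (2.), let $h\notin K$ be such an element, and let $(s,t)$ be a component of the complement of its fixed set. This arc meets $\Theta$, because $h$ is affine on gaps. Also, $h$ fixes some $z\in\Theta\cap(t,s)$. By (1.), a fundamental interval $I$ for $h$ in $(s,t)$ has $\mu(I,(t,z])>0$ or $\mu(I,[z,s))>0$. By symmetry assume the first, and invert $h$ if necessary so that it moves $I$ towards $s$. The sets of chords from $h^jI$ to $(t,z]$, $j\geq 0$, are disjoint and have the same positive measure. All these chords have $[\sup I,t]$ on one side and $[z,s]$ on the other, so their total measure is finite. This is a contradiction.\ep

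\begin{lemma}[position of components]\label{lemma:position} If $\CC'\neq\CC$ is another component, then there are gaps $D$ of $\CC$ and $D'$ of $\CC'$ with $D\cup D'=\Omega$.
\end{lemma}
\proof{} Let $A\in\CC'$. For each member of $\CC$, one of $A,A^\ast$ lies in a side of that member. It cannot be $A$ for one member and $A^\ast$ for a member crossing it. By connectedness, one of $A,A^\ast$ lies in a side of every member of $\CC$. It therefore lies in one block of every finite connected subfamily, and hence in a gap. Crossing members of $\CC'$ give the same gap, since their sides intersect. So there is a gap $D$ containing a side of every member of $\CC'$. Then $D^\ast$ lies in a side of every member of $\CC'$, and hence in a gap $D'$.\ep

\subsubsection{Circles with a gap.}
\begin{prop}\label{prop:gap} If $\CC$ has a gap $D$, then $G$ has a good subgroup.
\end{prop}
\proof{} Let $P$ be the group of orientation preserving elements of $H$ which preserve $D$. By lemma \ref{lemma:chords}(2.), $P/K$ acts freely on $\TT\minus\overline D$, so it is abelian by H\"older's theorem. Hence $P$ is virtually abelian. It fixes $D\in\MM$, so $\rk P\leq n$ by theorem \ref{thm:rank}. We shall find a subgroup of $P$ of codimension one, using tracks in the manner of Dunwoody \cite{Du}.

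Since $G$ is finitely presented, for some $\ell$ the Cayley graph becomes simply connected when a $2$-cell is attached to every closed path of length at most $\ell$. Put $t=aq^{-\ell}/2$. Let $U$ be the set of $x\in G$ for which $\CC$ has three disjoint arcs, each of $\nu_x$-measure at least $t$.

\emph{The set $U$ is $H$-finite.} If $x\in U$, then $x^{-1}\CC$ has three disjoint arcs of $\nu$-measure at least $t$. Their product is a subset of $\Omega^3$ of measure at least $t^3$. A point of this product has at most one coordinate in any given gap. So by lemma \ref{lemma:position}, the products coming from distinct components are disjoint. Hence there are at most $t^{-3}$ components $x^{-1}\CC$ with $x\in U$, that is, at most $t^{-3}$ cosets $Hx$.

Let $E=\widehat D$. For $e\in\delta E$ let $x_e$ be its end in $E$. Call $e$ \emph{inner} if $x_e\in U$, and \emph{outer} otherwise. At most one gap has $\nu_x$-measure greater than $1/2$. So $U\cap E$ is $P$-finite, and the set of inner edges is $P$-finite too.

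Let $e$ be outer and $x=x_e$. We have $\nu_x(D^\ast)\geq 2a$. If every gap in $D^\ast$ had $\nu_x$-measure less than $a$, we could divide $D^\ast$ into two arcs of $\CC$ of measure at least $a/2$, and $x$ would lie in $U$. So there is a gap $D(e)\neq D$ with $\nu_x(D(e))\geq a$. As $x\notin U$, no third gap has $\nu_x$-measure at least $t$. So $D(e)$ is unique, and by the Harnack inequality $D(e)=D(e')$ whenever $e$ and $e'$ are outer edges of a common $2$-cell.

\emph{For each gap $D'\neq D$, the set $V=\{x\,|\,\nu_x(D)\geq a,\ \nu_x(D')\geq a\}$ is $P$-finite.} By lemma \ref{lemma:chords}(1.), the members of $\CC$ separating $D$ from $D'$ have measure $\sigma>0$. So for $x\in V$, the component $x^{-1}\CC$ meets $\{A\,|\,\psi_A(1)\geq a\}$ in measure at least $\sigma$. Distinct components are disjoint, so $V$ meets only finitely many cosets $Hx$. If $hx\in V$ with $h\in H$, then $h^{-1}D$ is one of the finitely many gaps of $\nu_x$-measure at least $a$. So $V\cap Hx$ is $P$-finite.

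Divide $\delta E$ into \emph{tracks}, the classes of the equivalence relation generated by lying on a common $2$-cell. The boundary of each $2$-cell crosses each track an even number of times. So every track has the form $\delta E'$ for some $E'\subseteq G$. As in lemma \ref{lemma:codim}, choose $x\in E$ and $y\notin E$ from which the walk, with positive probability, never crosses $\delta E$. A path from $x$ to $y$ crosses some track $\tau=\delta E'$ an odd number of times, so $E'$ separates $x$ from $y$.

If $\tau$ has no inner edge, then $D(e)$ is constant on it. Otherwise each outer edge of $\tau$ is joined, through outer edges, to one which shares a $2$-cell with an inner edge. In both cases the gaps $D(e)$, $e\in\tau$, lie in finitely many $P$-orbits. By the two italicized statements and the remark on inner edges, $\tau$ is $P$-finite. Since $P$ permutes the tracks, the stabilizer of $\tau$ in $P$ has finitely many orbits on $\tau$. Lemma \ref{lemma:codim} now gives a good subgroup.\ep

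\subsubsection{Circles without gaps.}
If $\CC$ has no gap, then $H=G$ by lemma \ref{lemma:position}. Recall that a group of homeomorphisms of $\TT$ is a \emph{convergence group} if every sequence in it has a subsequence which converges uniformly to a homeomorphism, or converges to a constant locally uniformly off one point. An orientation preserving convergence group is conjugate to a subgroup of $PSL_2(\RR)$. This is due to Tukia \cite{Tu}, Gabai \cite{Ga} and Casson and Jungreis \cite{CJ} for discrete groups, and to Hinkkanen \cite{Hi} for non-discrete ones. Let $\Lambda$ be the orientation preserving subgroup of $G/K$.

\begin{lemma}\label{lemma:convergence} If $\CC$ has no gap and $\mu$ has no atom, then $\Lambda$ is a convergence group.
\end{lemma}
\proof{} Let $g_j\in\Lambda$. After passing to a subsequence, suitable lifts to $\RR$ converge pointwise to a non-decreasing function $\phi$ with $\phi(s+1)=\phi(s)+1$. We claim that if $\phi$ is constant on some interval, then it is constant on an open interval of length $1$. This suffices. Indeed, if neither $(g_j)$ nor $(g_j^{-1})$ has a subsequence converging to a constant off one point, then $\phi$ has no interval of constancy and no jump, and the convergence is uniform.

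Suppose $(s,t)$ is a maximal open interval of constancy, of length less than $1$, and let $z\in\TT$ be the value of $\phi$ on it. By lemma \ref{lemma:chords}(1.) there are open arcs $I$ and $J$, with closures in $(s,t)$ and $(t,s)$, such that $\mu(I,J)>0$. The arcs $g_jI$ shrink to $z$, while the arcs $g_jJ$ eventually stay in a compact set $J'$ not containing $z$. Put $z_j=g_j^{-1}z$. Then
\begin{equation*}
\mu(I\minus\{z_j\},J)\leq\mu(g_jI\minus\{z\},J')\to 0.
\end{equation*}
Since $\mu(I,J)>0$, there is $j_0$ such that $z_j$ equals a fixed point $z'\in I$ for all $j\geq j_0$, and $\mu(\{z'\},J)>0$.

Thus $\mu(\{z'\},\cdot\,)$ is a non-zero, locally finite, non-atomic measure on the line $\TT\minus\{z'\}$, invariant under the stabilizer $\Lambda'$ of $z'$. An element of $\Lambda'$ fixing a point of this line preserves the distribution function of the measure. It then has infinitely many fixed points, and is trivial by lemma \ref{lemma:chords}(2.). So $\Lambda'$ acts freely on the line.

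The elements $k_j=g_{j_0}^{-1}g_j$ lie in $\Lambda'$. They shrink $I$ to $z'$ and keep $J$ in a compact part of the line. So $\Lambda'$ is non-trivial, and there is $k\in\Lambda'$ with $k^{-1}(y)<k_j(y)<k(y)$ for some $y\in J$ and all large $j$. By freeness the same inequalities hold at every point of the line. Hence $k_j$ cannot shrink $I$ to $z'$, a contradiction.\ep

\begin{prop}\label{prop:no gap} If $\CC$ has no gap and $\mu$ has no atom, then $G$ has a good subgroup.
\end{prop}
\proof{} We may assume $\Lambda\leq PSL_2(\RR)$. It is non-amenable, so it is discrete or dense. We exclude density as Carri\`ere and Ghys do in \cite{CG}. A dense subgroup of $PSL_2(\RR)$ contains a dense free subgroup \cite{BG}. Hence every neighbourhood of the identity contains two elements of $\Lambda$ which freely generate a free group. Let $\theta$ be the uniform measure on preimages of these elements in $G$ and their inverses. Its norm in the regular representation is $\sqrt 3/2$ \cite{Ke}. On the other hand, a continuous compactly supported function on chords gives a vector of $L^2(\mu)$ which is almost invariant under elements close to the identity. This contradicts proposition \ref{prop:measure}(2.).

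So $\Lambda$ is a finitely generated non-elementary discrete group. Let $g\in G$ map to a hyperbolic element. The group $\langle K,g\rangle$ is virtually abelian of rank $\rk K+1$. It fixes an arc joining the two fixed points of $g$, and this arc is a minimal cut. By theorem \ref{thm:rank}, $\rk K\leq n-1$. Finally, $\Lambda$ virtually splits over a trivial or cyclic subgroup, whose preimage in $G$ is good.\ep

\section{Splittings.}\label{section:main}
We now drop the standing assumptions. A \emph{Fuchsian group} will mean a finitely generated non-elementary discrete group of isometries of the hyperbolic plane.

\begin{thm}\label{thm:main} Let $G$ be a tame group, for example a CAT(0) group which is not virtually abelian, and let $n\geq 0$ be an integer. The following are equivalent:
\begin{enumerate}
\item $G$ is coarsely separated by a family of growth $O(r^n)$;
\item $G$ is coarsely separated by a quasiflat of dimension at most $n$;
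\item $G$ has a virtually abelian subgroup of codimension one and of rank at most $n$;
\item $G$ splits over a virtually abelian subgroup of rank at most $n$, or $G$ has a virtually abelian normal subgroup of rank at most $n-1$ with Fuchsian quotient;
\item a subgroup of finite index in $G$ splits over a virtually abelian subgroup of rank at most $n$.
\end{enumerate}
If $G$ acts geometrically on a CAT(0) space $X$, these are also equivalent to $X$ being coarsely separated by a flat of dimension at most $n$.
\end{thm}

\subsection{Finishing the proof.}
\proof{of theorem \ref{thm:main}} Assume (1.), and let $\mu$ be the measure of proposition \ref{prop:measure}. If $\mu$ has an atom, use corollary \ref{cor:atom}. If its support is nested, use proposition \ref{prop:nested}. In the remaining case there is a component, and proposition \ref{prop:gap} or proposition \ref{prop:no gap} applies. Thus (1.) implies (3.).

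Assume (3.), and let $m\leq n$ be the least rank of a virtually abelian subgroup of codimension one. As $G$ is tame, $m$ is also the least Hirsch length of a virtually polycyclic subgroup of codimension one. The algebraic torus theorem \cite{DS} says that in this situation one of three things happens: $G$ is virtually polycyclic; $G$ splits over a virtually polycyclic subgroup of Hirsch length $m$; or $G$ has a virtually polycyclic normal subgroup of Hirsch length $m-1$ with Fuchsian quotient. The first is impossible, so (4.) holds.

A Fuchsian group virtually splits over a trivial or cyclic subgroup, so (4.) implies (5.). Edge groups have codimension one, so (5.) implies (3.). A subgroup as in (3.) is undistorted, hence a quasiflat, and this gives (2.). In the CAT(0) case its orbits are at finite Hausdorff distance from a flat, by the flat torus theorem. Finally, a quasiflat of dimension at most $n$ has growth $O(r^n)$, so (2.) implies (1.).\ep

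\subsection{Quasi-isometry invariance.}
Let $\kappa(G)\in\{0,1,\ldots,\infty\}$ be the least rank of a virtually abelian subgroup over which $G$ virtually splits.

\begin{cor}\label{cor:qi} Quasi-isometric CAT(0) groups have the same value of $\kappa$. So do quasi-isometric tame groups.

Suppose, moreover, that a finitely generated group splits over an undistorted virtually abelian subgroup of rank $n$. Then every tame group quasi-isometric to it splits over a virtually abelian subgroup of rank at most $n$, or is an extension of a Fuchsian group by a virtually abelian group of rank at most $n-1$.
\end{cor}
\proof{} Condition (1.) of theorem \ref{thm:main} is a quasi-isometry invariant, and it holds in any group with an undistorted virtually abelian subgroup of codimension one and rank $n$. This settles the tame case. A group quasi-isometric to $\ZZ^d$ is virtually $\ZZ^d$, and $\kappa$ is then $d-1$ if $d\geq 1$, and $\infty$ if $d=0$.\ep\\

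Neither qualification in the theorem can be removed.
\begin{example} Let $\Delta$ be a co-compact hyperbolic triangle group and $n\geq 1$. The CAT(0) group $\Delta\times\ZZ^{n-1}$ is coarsely separated by an $n$-flat. It does not split over a virtually abelian subgroup, since $\Delta$ fixes a point in every tree it acts on, and a non-trivial action would make it fix an edge. So the Fuchsian alternative in (4.) does occur.
\end{example}
\begin{example}\label{ex:exact} Let $M$ be a CAT(0) group which is not hyperbolic and contains no copy of $\ZZ^2$, such as Martelli's example (see \cite{AH}). It contains a $2$-dimensional quasiflat (\cite{BH}, theorem III.H.1.5). This quasiflat coarsely separates the CAT(0) group $M\ast\ZZ$, which has no abelian subgroup of rank $2$. So `rank at most $n$' cannot be replaced by `rank $n$', except for the least possible $n$.
\end{example}

Step 4 in the proof of theorem \ref{thm:rank} gains an unbounded factor over $R^{m-1}$, but it does not gain a power of $R$. We therefore leave the following open.
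\begin{question} Let $G$ be a CAT(0) group. If $\kappa(G)=m<\infty$, can $G$ be coarsely separated by a family of growth $o(r^m)$? If $\kappa(G)=\infty$, can it be coarsely separated by a family of subexponential growth?
\end{question}

\end{document}
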